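# Global solutions, Gaussian tails and mixing for the 2D Navier–Stokes equations with noise rougher than white

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Navier–Stokes equations on the two-dimensional torus, forced by a noise of arbitrary intensity that is κ derivatives rougher than space-time white noise, for any κ < 1/2. We prove that solutions do not explode, that invariant measures exist, and that they have Gaussian tails. For non-degenerate noise we prove exponential mixing in total variation. This answers questions left open by Hairer–Rosati and by Hairer–Zhao.

## 1. Introduction

Let $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ carry the normalised Lebesgue measure. Let $P$ be the projection onto mean-zero divergence-free fields, and for such fields put $B(f,g)=P\operatorname{div}(f\otimes g)=P(f\cdot\nabla g)$. Consider

$$du=(\Delta u-B(u,u))\,dt+dW,\qquad W=\sum_{k\in\mathbb Z^2\setminus\{0\}}\phi_k\beta_ke_k .\tag{1}$$

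Here $e_k=i|k|^{-1}k^\perp e^{ik\cdot}$. The $\beta_k$ are standard complex Brownian motions, independent except that $\beta_{-k}=\overline{\beta_k}$. We assume

$$0\le\phi_k=\phi_{-k}\le C_\phi|k|^\kappa,\qquad 0<\kappa<\tfrac12,\qquad C_\phi<\infty. \tag{2}$$

Space-time white noise is the case $\phi_k\equiv1$.

### Previous results

* For white noise, Da Prato and Debussche [DD] constructed global solutions for almost every initial datum, using the explicit Gaussian invariant measure. The strong Feller property [ZZ] extends this to every datum.
* Hairer and Rosati [HR] proved pathwise global existence for white noise plus a smoother perturbation. Their proof needs the linear solution to be log-correlated. They state that they cannot rule out explosion for even slightly rougher noise.
* Hairer and Zhao [HZ] treated bounded $\phi_k$ with $\limsup\phi_k$ *sufficiently small*. They obtained an invariant measure and, for non-degenerate noise, exponential mixing and the tail bound $\exp(-c\sqrt K)$. They leave open whether an invariant measure exists at large intensity [HZ, Remark 1.4].
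* For rougher noise, Lü and Zhu [LZ] constructed non-unique weak solutions by convex integration. This does not decide whether the unique local solution explodes.

### The new result

Write $\mathcal C^\theta$ for the closure of the smooth functions in $B^\theta_{\infty,\infty}$, and $E_a$ for the mean-zero divergence-free fields in $\mathcal C^{-a}$. Let $\Pi_N$ be the projection onto the modes $|k|\le N$. For smooth initial data, equation (1) with noise $W^N=\Pi_NW$ has a classical global solution $u^N$, smooth in space. Put

$$d_{s,\varepsilon}(u)=\inf\{\|v\|_{L^2}:\ \|u-v\|_{\mathcal C^{-s}}\le\varepsilon\}.$$

**Theorem.** *Assume (2) and let $a\in(\kappa,1/2)$.*

**(i)** *For each $x\in E_a$, the unique local solution of (1) from $x$, defined in Section 2, is almost surely global. For any smooth $x_N\to x$ in $E_a$ and any $T$, the solutions $u^N$ from $x_N$ converge to it in probability in $C([0,T];E_a)$. The solutions define a Feller Markov semigroup $\mathcal P_t$.*

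**(ii)** *There is an invariant probability measure. For every invariant probability measure $\pi$ and all $s>\kappa$, $\varepsilon>0$, there is $\lambda>0$ such that*
$$\int\exp\big(\lambda\, d_{s,\varepsilon}(u)^2\big)\,\pi(du)<\infty .$$

**(iii)** *If $\inf_k\phi_k>0$, then $\pi$ is unique and, for some $C,c>0$,*
$$\|\mathcal P_t(x,\cdot)-\pi\|_{TV}\le C(1+\|x\|_{L^2+\mathcal C^{-a}})e^{-ct},\qquad x\in E_a,\ t\ge0.$$

Part (i) answers the question of [HR]. Parts (ii) and (iii) remove the smallness assumption of [HZ], allow unbounded $\phi_k$, and improve the tail bound to $\exp(-cK^2)$. The exponent 2 is optimal, since $\pi$ is Gaussian for white noise.

Unlike in [HR], our exceptional null set may depend on $x$. We do not treat the remaining subcritical range $1/2\le\kappa<1$.

### Method

The starting point is the idea used by Brzeźniak, Debbi and Goldys [BDG] for the fractional Burgers equation, following [DG]. One writes $u=v+z$ and makes the rough part $z$ *small, however strong the noise is*. Dissipation then absorbs the interaction of $v$ and $z$ in an energy estimate. The Krylov–Bogoliubov and Girsanov theorems are applied afterwards.

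In [BDG], $z$ is a strongly damped stochastic convolution. Related splittings appear in [GP, HR, HZ]. We instead obtain $z$ by *clipping each Littlewood–Paley block of $u$ pointwise*, in the manner of translation-invariant wavelet thresholding [CD]. The associated energy is translation invariant. As a result, the dangerous term $\langle v,v\cdot\nabla z\rangle$ is a sum of commutators, and it is small even though $z$ is controlled only in a norm of negative regularity (Lemma 5). As in [HZ], we apply Itô's formula to the energy.

### Conventions

Fix exponents and an even integer $p\ge4$ such that

$$\kappa<a<s<\sigma<b<\tfrac12,\qquad (1+s)(1-2/p)>1+a. \tag{3}$$

The last condition is equivalent to $s(p-2)>ap+2$.

Choose a smooth real radial $\psi$, supported in $\{1/2\le|\xi|\le2\}$, with $\sum_{j\ge0}\psi(2^{-j}\xi)^2=1$ for $|\xi|\ge1$. Let $A_j$ be the multiplier with symbol $\psi(2^{-j}k)$. Put $\Delta_j=A_j^2$, and let $\Delta_{-1}$ be the mean. Then $\|f\|_{\mathcal C^\theta}=\sup_j2^{j\theta}\|\Delta_jf\|_\infty$. Write $If(t)=\int_0^te^{(t-\tau)\Delta}f(\tau)\,d\tau$.

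We use the following standard facts [BCD, Chapter 2]. In both scales $\mathcal C^\theta$ and $H^\theta$, the operator $e^{t\Delta}$ gains $\eta\ge0$ derivatives at cost $t^{-\eta/2}$ on bounded time intervals. For $j\ge0$ and $1\le q\le\infty$,
$$\|e^{t\Delta}P\Delta_jf\|_q\lesssim e^{-c4^jt}\|f\|_q.$$
The maps $I:L^2_TH^\theta\to L^2_TH^{\theta+2}$ and $e^{t\Delta}:H^\theta\to L^2_TH^{\theta+1}$ are bounded. The space $\mathcal C^{1/2}$ is an algebra, and

$$\|fg\|_{\mathcal C^{-\theta}}\lesssim\|f\|_{\mathcal C^{1/2}}\|g\|_{\mathcal C^{-\theta}}\quad(0<\theta<\tfrac12),\qquad
\|fg\|_{H^{-\sigma}}\lesssim\|f\|_{H^\sigma}\|g\|_{\mathcal C^{-s}},\tag{4}$$

$$\Big\|fg-\sum_{|i-i'|\le2}\Delta_if\,\Delta_{i'}g\Big\|_{\mathcal C^{-2s}}\lesssim\|f\|_{\mathcal C^{-s}}\|g\|_{\mathcal C^{-s}}.\tag{5}$$

Constants never depend on $N$.

## 2. Local solutions

We carry the expansion of [DD] one step further. Let $X_k(t)=\phi_k\int_0^te^{-|k|^2(t-\tau)}d\beta_k(\tau)$, and define

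$$X^N=\sum_{|k|\le N}X_ke_k,\qquad Y^N=-IB(X^N,X^N),\qquad Z^N=X^N+Y^N,$$
$$\Xi^N=-I\big[B(Z^N,Z^N)-B(X^N,X^N)\big].$$

**Lemma 1.** *For every $T$, the pair $(Z^N,\Xi^N)$ converges in probability in $C_T\mathcal C^{-a}\times C_T\mathcal C^{1-a}$ to a limit $(Z,\Xi)$. Every moment of*
$$M_N=1+\|Z^N\|_{C_T\mathcal C^{-a}}+\|\Xi^N\|_{C_T\mathcal C^{1-a}}+\|B(Z^N,Z^N)\|_{L^p_T\mathcal C^{-2}}$$
*is bounded uniformly in $N$.*

*Proof.* We drop the index $N$. Suppose a spatially stationary field $F$ lies in the Wiener chaoses of order at most three and satisfies $\mathbf E|\hat F(n)|^2\le L^2\langle n\rangle^{2\theta-2}$. Then $\mathbf E|\Delta_jF|^2\lesssim L^22^{2j\theta}$ pointwise. Hypercontractivity and Besov embedding give

$$\mathbf E\|F\|^q_{\mathcal C^{-\theta-\eta}}\lesssim L^q\qquad(1\le q<\infty,\ \eta>0).\tag{6}$$

Below, $\eta>0$ is small. We have $\mathbf E|X_k(t)|^2\lesssim|k|^{2\kappa-2}$ and $\mathbf E|X_k(t)-X_k(t')|^2\lesssim|t-t'|^\eta|k|^{2\kappa+2\eta-2}$. By (6) and Kolmogorov's criterion, $X$ has all moments in $C_T\mathcal C^{-a}$.

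Next, $|B(e_l,e_{l'})|\le|l+l'|$. In particular $B(e_l,e_{-l})=0$, so $B(X,X)$ lies in the second chaos. Its mode $n\ne0$ has second moment at most
$$C|n|^2\sum_{l+l'=n}|l|^{2\kappa-2}|l'|^{2\kappa-2}\lesssim|n|^{4\kappa}.$$
Thus $B(X,X)$ has all moments in $L^q_T\mathcal C^{-1-2\kappa-\eta}$ for every $q<\infty$. It follows that $Y$ has all moments in $C_T\mathcal C^{1-2\kappa-2\eta}$, which embeds in $C_TL^\infty$. Minkowski's inequality also gives $\mathbf E|\hat Y(t,n)|^2\lesssim|n|^{4\kappa-4}$.

Now consider
$$X\otimes Y(t)=-\sum_{k,l,l'}\int_0^te^{-|l+l'|^2(t-\tau)}X_k(t)X_l(\tau)X_{l'}(\tau)\,d\tau\ \,e_k\otimes B(e_l,e_{l'}).$$
The third-chaos part of its mode $n$ has second moment at most
$$C\sum_{k+m=n}|k|^{2\kappa-2}|m|^{4\kappa-4}\lesssim\langle n\rangle^{2\kappa-2}.$$
To see the last bound, split the sum at $|k|=|n|/2$ and use $4-4\kappa>2$.

The first-chaos part comes from $k=-l$, $l'=n$, and from the symmetric pairing. Its $L^2(\Omega)$ norm is at most
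$$C|n|^{\kappa-1}\sum_{l\ne0,-n}|l|^{2\kappa-2}|l+n|^{-1}\lesssim|n|^{\kappa-1}.$$
Indeed, the summand is at most $|l|^{2\kappa-3}+|l+n|^{2\kappa-3}$, and $3-2\kappa>2$.

By (6), $Z\otimes Z-X\otimes X$ therefore has all moments in $L^q_T\mathcal C^{-\kappa-\eta}$ for every $q<\infty$. This gives the bounds on $\Xi$ and $B(Z,Z)$.

All these estimates are multilinear in the coefficients of the factors $X$. In the difference between levels $N<N'$, each term contains a factor $X^{N'}-X^N$, whose coefficients are at most $C_\phi N^{-\eta}|k|^{\kappa+\eta}$. Repeating the estimates with $\kappa+\eta<a$ in place of $\kappa$ shows that the sequences are Cauchy. ∎

We call $u=Z+w$ a *solution of (1) from $x$* if

$$w=e^{t\Delta}x+\Xi-I\big[B(w,w)+B(w,Z)+B(Z,w)\big]\tag{7}$$

and $w$ belongs to the class in the next lemma with $\theta=a$. The field $w^N=u^N-Z^N$ solves (7) with data $(x_N,Z^N,\Xi^N)$.

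**Lemma 2.** *Let $a\le\theta<1/2$ and $\nu=1/4+\theta/2$. Consider deterministic mean-zero divergence-free data $(x,Z,\Xi)\in E_\theta\times C_T\mathcal C^{-a}\times C_T\mathcal C^{1/2}$ of norm at most $L$, with $\Xi(0)=0$. For some $T_0(L)>0$, equation (7) has a unique solution in $C([0,T_0];E_\theta)\cap C((0,T_0];\mathcal C^{1/2})$ with*
$$|||w|||:=\sup_{0<t\le T_0}\big(\|w(t)\|_{\mathcal C^{-\theta}}+t^\nu\|w(t)\|_{\mathcal C^{1/2}}\big)<\infty .$$
*It satisfies $|||w|||\lesssim L$ and is Lipschitz in the data.*

*Proof.* The first two terms of (7) have norm $\lesssim L$. By (4) and heat smoothing,
$$\|IB(w,w')(t)\|_{\mathcal C^{1/2}}\lesssim|||w|||\,|||w'|||\int_0^t(t-\tau)^{-1/2}\tau^{-2\nu}d\tau,$$
$$\|IB(w,Z)(t)\|_{\mathcal C^{1/2}}+\|IB(Z,w)(t)\|_{\mathcal C^{1/2}}\lesssim L|||w|||\int_0^t(t-\tau)^{-1/2-\nu}\tau^{-\nu}d\tau .$$
In $\mathcal C^{-\theta}$ the same bounds hold with an extra factor $(t-\tau)^\nu$. Since $\nu<1/2$, these bilinear maps have norm $O(T_0^{1/2-\nu})$, and the contraction principle applies. ∎

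Restarting gives a maximal solution on an interval $[0,T_*)$. If $T_*<\infty$, then $\|w(t)\|_{\mathcal C^{1/2}}\to\infty$ as $t\uparrow T_*$. If the data converge, then the solutions converge in the above norm on every $[0,T']$ with $T'<T_*$.

## 3. The clipped energy

For $\xi\in\mathbb R^2$ put $\omega(\xi)=|\xi|^{p-2}/(1+|\xi|^{p-2})$. Let $G$ be the smooth radial function with $G(0)=0$ and $\nabla G(\xi)=\omega(\xi)\xi$. The eigenvalues of $\nabla^2G$ are $\omega$ and $\omega+(p-2)\omega(1-\omega)$. Hence $G$ is convex, and

$$\omega\,\mathrm{Id}\le\nabla^2G\le(p-1)\omega\,\mathrm{Id},\qquad G\asymp\omega|\xi|^2\asymp\min(|\xi|^p,|\xi|^2),\tag{8}$$

$$|\xi-\nabla G|\le1,\qquad|\nabla G|\lesssim\min(G^{1/2},G^{1-1/p}),\qquad\omega\lesssim G^{1-2/p}.\tag{9}$$

Let $\delta\in(0,1]$ and $r_j=\delta2^{js}$. For $u\in E_a$ write $u_j=A_ju$, and define

$$V_j(u)=r_j^2\int G(u_j/r_j),\qquad V=\sum_{j\ge0}V_j,\qquad D=\sum_{j\ge0}4^jV_j\ \ge V .$$

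We have $V_j(u)\lesssim r_j^{2-p}2^{jap}\|u\|_{\mathcal C^{-a}}^p$, which is summable by (3). Since $|\nabla^mG|\lesssim|\xi|^{p-m}$ for $m\le3$, the series for $V$ and its first three derivatives converge uniformly on bounded subsets of $E_a$. So $V$ is continuous on $E_a$, and Itô's formula applies to $V(u^N)$. From $G(\xi+\xi')\lesssim|\xi|^2+|\xi'|^p$ we also get

$$V(u)\le C_\delta\big(1+\|u\|_{L^2+\mathcal C^{-a}}\big)^p.\tag{10}$$

The splitting of $u$ is defined by

$$\mu_j=r_j\nabla G(u_j/r_j),\qquad\zeta_j=u_j-\mu_j,\qquad v=\sum_jPA_j\mu_j,\qquad z=\sum_jPA_j\zeta_j .$$

Then $u=v+z$, and the derivative of $V$ at $u$ is $\langle v,\cdot\rangle$. If $u$ is smooth, then $\mu_j$ and $\zeta_j$ decay rapidly in $j$ in every $C^m$, so $v$ and $z$ are smooth.

In this section, constants are independent of $\delta$ unless marked otherwise.

**Lemma 3.** *We have*
$$\|\mu_j\|_2^2\lesssim V_j,\quad\|v\|_2^2\lesssim V,\quad\|\nabla v\|_2^2\lesssim D,\quad\|\zeta_j\|_\infty\le r_j,\quad\|z\|_{\mathcal C^{-s}}\lesssim\delta,$$
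*and*
$$|\langle v,g\rangle|\le C_\delta D^{1-1/p}\|g\|_{\mathcal C^{-2}}.\tag{11}$$

*Proof.* The first line follows from (9) and the finite overlap of the Fourier supports. By (9) and Hölder's inequality,
$$4^j\|\mu_j\|_1\lesssim4^jr_j(V_j/r_j^2)^{1-1/p}\le2^{2j/p}r_j^{-1+2/p}D^{1-1/p}.$$
This is summable because $s(p-2)>2$. Since $\|PA_jg\|_\infty\lesssim4^j\|g\|_{\mathcal C^{-2}}$, (11) follows. ∎

The next lemma is an Orlicz version of the nonlinear Bernstein inequality of Danchin and Planchon (see [P]).

**Lemma 4.** *There is $c_0>0$ such that $\langle v,-\Delta u\rangle\ge c_0D$ for all smooth $u\in E_a$.*

*Proof.* Put $f=u_j/r_j$ and $\mathcal D_j=\sum_l\int\partial_lf\cdot\nabla^2G(f)\partial_lf$. Then $\langle v,-\Delta u\rangle=\sum_jr_j^2\mathcal D_j$. It suffices to prove $4^j\int G(f)\lesssim\mathcal D_j$.

Write $f=2^{-j}\sum_l\partial_lg_l$, where $g_l=2^j\partial_l\Delta^{-1}f$. Each $g_l$ is the convolution of $f$ with a scalar kernel whose $L^1$ norm is bounded uniformly in $j$. Jensen's inequality and (8) give $\int G(g_l)\lesssim\int G(f)$. Since $\omega$ is radially increasing, we also have $\omega(f)|g_l|^2\lesssim G(f)+G(g_l)$.

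Convexity, integration by parts and Cauchy–Schwarz now give
$$\int G(f)\le\int\nabla G(f)\cdot f=-2^{-j}\sum_l\int\partial_lf\cdot\nabla^2G(f)g_l\lesssim2^{-j}\mathcal D_j^{1/2}\Big(\int G(f)\Big)^{1/2}.$$
This is the required bound. ∎

**Lemma 5 (main cancellation).** *For all smooth $u\in E_a$, $\ |\langle v,v\cdot\nabla z\rangle|\le C_0\delta D$.*

*Proof. Step 1: an identity.* Put
$$\rho_j=\mu_j-A_jv=A_jz-\zeta_j,\qquad R_jf=PA_j(v\cdot\nabla f)-v\cdot\nabla A_jf .$$
We use two facts:

$$\sum_jPA_j\rho_j=0,\qquad\langle\mu_j,v\cdot\nabla\zeta_j\rangle=0.\tag{12}$$

The first follows from the definition of $v$ and $\sum_jA_j^2v=v$. The second holds because $\operatorname{div}v=0$ and
$$\mu_j\cdot(v\cdot\nabla\zeta_j)=v\cdot\nabla\big(r_j^2G(u_j/r_j)-\tfrac12|\mu_j|^2\big).$$

By (12) and the antisymmetry of $v\cdot\nabla$,
$$\sum_j\langle\rho_j,R_jz\rangle=-\sum_j\langle\rho_j,v\cdot\nabla(\zeta_j+\rho_j)\rangle=\sum_j\langle A_jv,v\cdot\nabla\zeta_j\rangle .$$
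On the other hand,
$$\sum_j\langle\zeta_j,R_jv\rangle=\langle z,v\cdot\nabla v\rangle+\sum_j\langle A_jv,v\cdot\nabla\zeta_j\rangle .$$
Subtracting gives

$$\langle v,v\cdot\nabla z\rangle=\sum_j\langle\rho_j,R_jz\rangle-\sum_j\langle\zeta_j,R_jv\rangle.\tag{13}$$

*Step 2: commutator bounds,* in the style of [CET]. The operator $PA_j$ is convolution over $\mathbb R^2$ with $K_j=4^jK(2^j\cdot)$, where $K$ is a matrix-valued Schwartz function. Write $d_hf=f(\cdot-h)-f$. If $f=Pf$, then
$$R_jf=\sum_l\int\partial_lK_j(h)\,(d_hv^l)\,f(\cdot-h)\,dh=\sum_l\int\partial_lK_j(h)\,(d_hv^l)\,d_hf\,dh .$$
The second equality uses $\operatorname{div}v=0$. Since $\|d_hv\|_2\le|h|\|\nabla v\|_2$, the two formulas give

$$\|R_jf\|_2\lesssim\|\nabla v\|_2\|f\|_\infty,\qquad\|R_jv\|_1\lesssim2^{-j}\|\nabla v\|_2^2.\tag{14}$$

Apply the first bound to $f=\sum_{i\le j+3}\Delta_iz$, for which $\|f\|_\infty\lesssim r_j$. For $i\ge j+4$ we have $R_j\Delta_iz=PA_j\operatorname{div}(v\otimes\Delta_iz)$, and only modes of $v$ with $|k|\ge2^{i-2}$ contribute. Thus $\|R_j\Delta_iz\|_2\lesssim2^{j-i}r_i\|\nabla v\|_2$. Summing over $i$, we obtain
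$$\|R_jz\|_2\lesssim r_j\|\nabla v\|_2 .$$

By Lemma 3, $\|\rho_j\|_2\lesssim2^{-j}D^{1/2}$ and $\|\zeta_j\|_\infty\le r_j$. Both sums in (13) are therefore bounded by $C\sum_j2^{-j}r_jD\lesssim\delta D$. ∎

From now on, fix any $\delta\in(0,1]$ with $C_0\delta\le c_0/2$, and put $\gamma=c_0/16$. Constants may now depend on $\delta$ and on a time horizon $T\ge1$.

## 4. A priori estimates

Let $x\in E_a$ be smooth. Let $f$ be a progressively measurable force with values in $\Pi_NE_a$ and $\mathbf E\int_0^T\|f\|_2^2<\infty$. In this section $u$ is the spatially smooth solution of

$$du=(\Delta u-B(u,u)+f)\,dt+dW^N,\qquad u(0)=x.\tag{15}$$

The force $f$ is needed only for the Gaussian tails. Within this section, $Z,\Xi,M$ stand for $Z^N,\Xi^N,M_N$, and $w=u-Z$. The letter $m$ denotes a finite exponent, depending only on the parameters in (3), which may increase from line to line.

**Lemma 6.** *We have*
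$$dV(u)\le\Big(-4\gamma D+C+C\|f\|_{H^{-1}}^2+|\langle v,B(z,z)\rangle|\Big)dt+\langle v,dW^N\rangle .$$

*Proof.* Since $\langle v,u\cdot\nabla v\rangle=0$,
$$\langle v,B(u,u)\rangle=\langle v,v\cdot\nabla z\rangle+\langle v,B(z,z)\rangle .$$
Lemmas 4 and 5 give $\langle v,\Delta u\rangle-\langle v,v\cdot\nabla z\rangle\le-8\gamma D$. Also $|\langle v,f\rangle|\le\gamma D+C\|f\|^2_{H^{-1}}$.

By (2), (8), (9) and Hölder's inequality, the Itô correction is at most
$$C\sum_j4^{j(1+\kappa)}\int\omega(u_j/r_j)\lesssim\sum_j4^{j(1+\kappa)}\Big(\frac{D}{4^jr_j^2}\Big)^{1-2/p}\lesssim D^{1-2/p}.$$
The series converges by (3). The correction is thus at most $\gamma D+C$, whatever the size of $C_\phi$. ∎

To estimate $B(z,z)$ we compare $z$ with $Z$. Put
$$y=z-Z=w-v,\qquad Q_t=V(x)+\int_0^t\big(D+\|f\|_{H^{-1}}^2\big)\,d\tau .$$
At all times in $[0,T]$, $\|y\|_{H^{-1/2}}\lesssim\|y\|_{\mathcal C^{-s}}\lesssim M$. The point of the next estimate is that it is linear in $Q_t$.

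**Lemma 7.** *For $t\le T$, $\ \|y\|^2_{L^2_tH^{1/2}}\lesssim MQ_t+M^m$.*

*Proof.* We have $B(z,z)-B(Z,Z)=B(y,z)+B(Z,y)$. The mild form of (15) therefore gives $y=g-IB(v,v)$, where
$$g=e^{t\Delta}x+\Xi+If-v-I\big[B(v,z)+B(z,v)+B(y,z)+B(Z,y)\big].$$
By Lemma 3, $\|x\|_{H^{-1/2}}\lesssim1+V(x)^{1/2}$. The operator $IP\operatorname{div}$ maps $L^2_tH^{-\sigma}$ into $L^2_tH^{1/2}$, so (4) yields

$$\|g\|_{L^2_tH^{1/2}}^2\lesssim Q_t+M^2+M^2\|y\|^2_{L^2_tH^\sigma}.\tag{16}$$

We estimate the quadratic term in $L^1$:
$$\int_0^t\|\Delta_iIB(v,v)\|_1\lesssim4^{-i}\int_0^t\|v\|_2\|\nabla v\|_2\lesssim4^{-i}Q_t .$$
Pairing the identity $\Delta_iy=\Delta_ig-\Delta_iIB(v,v)$ with $\Delta_iy$ gives
$$\|\Delta_iy\|_2^2\le\|\Delta_ig\|_2^2+2\|\Delta_iy\|_\infty\|\Delta_iIB(v,v)\|_1 .$$
Here $\|\Delta_iy\|_\infty\lesssim M2^{is}$. Multiply by $2^i$, integrate in time, and sum over $i$. With (16), this gives
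$$\|y\|^2_{L^2_tH^{1/2}}\lesssim MQ_t+M^2+M^2\|y\|_{L^2_tH^\sigma}^2 .$$
Interpolation between $H^{-1/2}$ and $H^{1/2}$ gives $\|y\|_{H^\sigma}\lesssim M^{1/2-\sigma}\|y\|_{H^{1/2}}^{1/2+\sigma}$. Since $\sigma<1/2$, Young's inequality absorbs the last term at the cost of a power of $M$. ∎

**Lemma 8.** *For $\varepsilon\in(0,1)$ and $t\le T$,*
$$\int_0^t|\langle v,B(z,z)\rangle|\,d\tau\le\varepsilon Q_t+C_\varepsilon M^m .$$

*Proof.* For an integer $J\ge0$, write $y\otimes z+Z\otimes y=S_1+S_2$, where
$$S_2=\sum_{i>J}\ \sum_{|i'-i|\le2}\big(\Delta_iy\otimes\Delta_{i'}z+\Delta_{i'}Z\otimes\Delta_iy\big).$$
The term $S_1$ consists of the non-resonant products in (5) and the resonant products with $i\le J$. Since $2s<1$,
$$\|S_1\|_{\mathcal C^{-1}}\lesssim2^JM^2,\qquad\|S_2\|_2\lesssim M\sum_{i>J}2^{is}\|\Delta_iy\|_2\lesssim M2^{-J(1/2-s)}\|y\|_{H^{1/2}}.$$

Now $B(z,z)=B(Z,Z)+P\operatorname{div}S_1+P\operatorname{div}S_2$. Apply (11) to the first two terms. For the third, integrate by parts and use Lemma 7. The integral is then at most
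$$C2^JM^2Q_t^{1-1/p}+CM^{3/2}2^{-J(1/2-s)}(Q_t+M^m).$$
Choose the least $J$ with $CM^{3/2}2^{-J(1/2-s)}\le\varepsilon/2$. This is allowed because the argument is pathwise. Then $2^J$ is bounded by $C_\varepsilon$ times a fixed power of $M$, and Young's inequality finishes the proof. ∎

**Proposition 9.** *For $t\le T$,*

$$\mathbf EV(u(t))\le e^{\gamma-2\gamma t}V(x)+C+C\,\mathbf E\int_0^T\|f\|^2_{H^{-1}}.\tag{17}$$

*If $f=0$, then for some $\lambda>0$ independent of $N$ and $x$,*

$$\mathbf E\Big[\sup_{t\le T}V(u(t))+\int_0^TD\Big]\le C(1+V(x)),\tag{18}$$

$$\mathbf E\,e^{\lambda V(u(1))}\le C\exp\big(\lambda e^{-\gamma}V(x)\big).\tag{19}$$

*Proof.* Combine Lemma 6, the inequality $V\le D$, and Lemma 8 with $\varepsilon\le\gamma e^{-2\gamma T}$. For all $t\le T$,
$$e^{2\gamma t}V(u(t))+\gamma\int_0^tD\le(1+\gamma)V(x)+CM^m+C\int_0^T\|f\|_{H^{-1}}^2+\mathcal N_t,$$
where $\mathcal N_t=\int_0^te^{2\gamma\tau}\langle v,dW^N\rangle$.

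By this inequality and Lemma 1, the local martingale $\mathcal N$ is bounded below by an integrable random variable. Hence $\mathbf E\mathcal N_t\le0$. This proves (17) and bounds $\mathbf E\int_0^TD$. By (2), the quadratic variation of $\mathcal N$ is at most $C\int_0^TD$. The Burkholder–Davis–Gundy inequality then gives (18).

For (19) we use the Boué–Dupuis formula [BD]. If $\beta$ is a finite-dimensional Brownian motion on $[0,1]$ and $F$ is bounded and measurable, then
$$\log\mathbf Ee^{F(\beta)}=\sup_h\mathbf E\Big[F\Big(\beta+\int_0^\cdot h\Big)-\frac12\int_0^1|h|^2\Big],$$
where $h$ ranges over progressively measurable square-integrable processes.

Take $F=\lambda\min(V(u(1)),n)$, viewed as a function of the real Brownian motion driving $W^N$. Shifting by $h$ produces (15) with $\|f\|_{H^{-1}}\lesssim|h|$, uniformly in $N$ by (2). By (17) with $T=1$, the expectation on the right is at most
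$$\lambda e^{-\gamma}V(x)+C\lambda+(C\lambda-\tfrac12)\,\mathbf E\int_0^1|h|^2 .$$
Choose $\lambda\le1/(2C)$ and let $n\to\infty$. ∎

The energy $V$ controls only a scaling-critical norm. The dissipation upgrades this to a subcritical bound.

**Proposition 10.** *Let $f=0$ and $0<t_1\le T$. There is a finite deterministic constant $\Psi(R,t_1,T)$, independent of $N$ and $x$, such that*
$$M+\sup_{t\le T}V+\int_0^TD\le R\quad\Longrightarrow\quad\sup_{t_1\le t\le T}\|w(t)\|_{\mathcal C^{1/2}}\le\Psi(R,t_1,T).$$

*Proof.* Constants here may depend on $R,t_1,T$. Put $n(t)=\|w(t)\|_{H^{1/2}}$. Since $w=v+y$, Lemma 7 bounds $n$ in $L^2(0,T)$. So $n(t_0)\le C$ for some $t_0\in[0,t_1/3]$. Ladyzhenskaya's inequality gives $\int_0^T\|v\|_4^4\lesssim\int_0^TVD\le C$.

Restart (7) at $t_0$, and write its nonlinearity as $B(v,w)+B(z,w)+B(w,Z)$. By (4) and $H^{1/2}\subset L^4$,
$$n(t)\le C+C\int_{t_0}^t\Big[(t-\tau)^{-3/4}\|v(\tau)\|_4+(t-\tau)^{-3/4-\sigma/2}\Big]n(\tau)\,d\tau .$$
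Fix $2\le q<\infty$. By the Hardy–Littlewood–Sobolev, Hölder and Young inequalities, this integral operator, restricted to an interval $U$, has norm on $L^q(U)$ at most
$$C_q\big(\|v\|_{L^4(U;L^4)}+|U|^{1/4-\sigma/2}\big).$$
Partition $[t_0,T]$ into a bounded number of intervals $[\tau_i,\tau_{i+1}]$ on which this is at most $1/2$. Then
$$\|n\|_{L^q(\tau_i,\tau_{i+1})}\le C_q\big(1+\|n\|_{L^q(t_0,\tau_i)}\big).$$
By induction, $\|n\|_{L^q(t_0,T)}\le C_q$.

Next use the nonlinearity as written in (7). For $t\ge2t_1/3$,
$$\|w(t)\|_{H^{1-b}}\le C+C\int_{t_0}^t(t-\tau)^{-1+(b-\sigma)/2}\,(n^2+n)(\tau)\,d\tau\le C,$$
by Hölder's inequality with $q$ large. Here we used $\mathcal C^{1-a}\subset H^{1-b}$ for $\Xi$.

Since $H^{1-b}\subset\mathcal C^{-b}$, the field $w$ is bounded in $E_b$ on $[2t_1/3,T]$. For $t\ge t_1$, apply Lemma 2 with $\theta=b$, started at $t-T_0$ for a fixed small $T_0\le t_1/3$. This bounds $\|w(t)\|_{\mathcal C^{1/2}}$. ∎

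## 5. Proof of the theorem

### Part (i)

Let $w$ be the maximal solution of (7) with the limiting data $(x,Z,\Xi)$. Take smooth $x_N\to x$ and fix $T\ge1$. Pass to a subsequence along which the convergence in Lemma 1 is almost sure, and put
$$R=\liminf_N\Big(M_N+\sup_{t\le T}V(u^N)+\int_0^TD(u^N)\Big).$$
By (18), Lemma 1 and Fatou's lemma, $\mathbf ER\le C(1+V(x))$.

For $0<t<T_*$ with $t\le T$, we have $w^N(t)\to w(t)$ in $\mathcal C^{1/2}$. Taking $\Psi$ nondecreasing in its first argument, Proposition 10 gives

$$\|w(t)\|_{\mathcal C^{1/2}}\le\Psi(R+1,t_1,T)\qquad\text{for }t_1\le t\le T,\ t<T_* .\tag{20}$$

The blow-up criterion then forces $T_*>T$ almost surely. Since $T$ is arbitrary, $u$ is global.

Continuity in the data now gives both the convergence $u^N\to u$ and the Feller property. In particular, if $\mathcal P^N$ is the semigroup of $u^N$, then $\mathcal P_t^NF(x_N)\to\mathcal P_tF(x)$ for every $F\in C_b(E_a)$ and all smooth $x_N\to x$. We may therefore pass to the limit in $\mathbf E[F(u^N(t+\tau))\mid\mathcal F_\tau]=\mathcal P^N_tF(u^N(\tau))$. This proves the Markov property.

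### Part (ii)

By Fatou's lemma, (17) with $f=0$ and (19) pass to the limit. Iterating (17) with $T=1$, and using $e^{-\gamma}<1$ in (19), we obtain

$$\mathcal P_tV\le e^{2\gamma}e^{-\gamma t}V+C\quad(t\ge0),\qquad\mathcal P_1e^{\lambda V}\le\tfrac12e^{\lambda V}+C_1.\tag{21}$$

The law of $Z(1)$ is tight in $E_a$, and $\mathcal C^{1/2}$ embeds compactly in $\mathcal C^{-a}$. By (20) and Markov's inequality, for all $L,\eta>0$ there is a compact set $\mathcal K\subset E_a$ with

$$\mathcal P_1(x,\mathcal K)\ge1-\eta\qquad\text{whenever }V(x)\le L.\tag{22}$$

By (21) and (22), the family $\{\mathcal P_t(0,\cdot)\}_{t\ge1}$ is tight. The Krylov–Bogoliubov theorem gives an invariant measure.

If $\pi$ is any invariant measure, then (21) and Jensen's inequality give
$$\int\min(e^{\lambda V},L)\,d\pi\le\int\min(2^{-n}e^{\lambda V}+2C_1,L)\,d\pi .$$
Let $n\to\infty$ and then $L\to\infty$. This yields $\int e^{\lambda V}d\pi\le2C_1$.

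If $\delta$ is chosen small enough, Lemma 3 gives $d_{s,\varepsilon}(u)^2\le\|v\|_2^2\lesssim V(u)$. This proves the tail bound for every $s\in(a,1/2)$, and hence for every $s>a$.

Finally, let $\kappa<s\le a$ and choose $a'\in(\kappa,s)$. Since $u(1)=Z(1)+w(1)\in E_{a'}$ almost surely, $\pi$ is carried by $E_{a'}$. By uniqueness, the semigroups for $a$ and $a'$ agree there. So the same argument applies with $a'$ in place of $a$.

### Part (iii)

We normalise total variation so that mutually singular probability measures are at distance 1. The next lemma uses a Girsanov shift, as in [BDG, Section 4] and [HM].

**Lemma 11.** *Assume $\inf\phi_k>0$. For every $L$ there are $T\in(0,1]$ and $\eta>0$ such that*
$$\|\mathcal P_T(x,\cdot)-\mathcal P_T(x',\cdot)\|_{TV}\le1-\eta\qquad\text{whenever }\|x\|_{\mathcal C^{-a}},\|x'\|_{\mathcal C^{-a}}\le L .$$

*Proof.* Let $u=Z+w$ be the solution from $x'$. Let $\tau$ be the first time at which $\|Z\|_{\mathcal C^{-a}}+\|\Xi\|_{\mathcal C^{1/2}}$ reaches a level $L'$. Choose $L'$ so that $\Omega_0=\{\tau>1\}$ has probability at least $1/2$.

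Let $\chi:[0,T]\to[0,1]$ be smooth, with $\chi=1$ on $[0,T/2]$ and $\chi(T)=0$. For small $T=T(L,L')$, the estimates of Lemma 2 give an adapted solution on $[0,T\wedge\tau]$ of
$$g=e^{t\Delta}(x-x')-I\big[B(u,g)+B(g,u)+\chi B(g,g)\big],$$
with $|||g|||\le C(L,L')$.

Put $f=\chi'g\,\mathbf 1_{t<\tau}$. It vanishes on $[0,T/2]$, so it is bounded in $\mathcal C^{1/2}\subset H^{1/4}$ by a deterministic constant. On $\Omega_0$,
$$(\partial_t-\Delta)(\chi g)=-B(u,\chi g)-B(\chi g,u)-B(\chi g,\chi g)+f .$$
Hence, on $\Omega_0$, the field $w+\chi g$ solves (7) with data $(x,Z,\Xi+If)$. At time $T$ it equals $w(T)$.

Let $\tilde W=W+\int_0^\cdot f$. Let $\tilde u^N$ be the classical solution driven by $\Pi_N\tilde W$, started from smooth $x_N\to x$. Then $\tilde u^N-Z^N$ solves (7) with data $(x_N,Z^N,\Xi^N+I\Pi_Nf)$. Moreover,
$$\|I(1-\Pi_N)f\|_{C_T\mathcal C^{1/2}}\lesssim\sup_t\|(1-\Pi_N)f\|_2\lesssim N^{-1/4}.$$
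By continuity in the data, $\tilde u^N(T)\to u(T)$ in probability on $\Omega_0$.

Since $\inf\phi_k>0$, we have $\int_0^T\sum_k\phi_k^{-2}|\hat f(k)|^2\le K$ for a deterministic $K=K(L,L')$. Girsanov's theorem gives a density $\mathcal E$ under which $\tilde W$ has the law of $W$, and $\mathbf E\,\mathcal E^{-1}\le e^K$. For $F\in C_b(E_a)$, Cauchy–Schwarz yields
$$\mathbf EF(\tilde u^N(T))\le e^{K/2}\big(\mathcal P_T^NF^2(x_N)\big)^{1/2}.$$
For $F\ge0$, letting $N\to\infty$ gives
$$\mathbf E[\mathbf 1_{\Omega_0}F(u(T))]\le e^{K/2}\big(\mathcal P_TF^2(x)\big)^{1/2}.$$
By approximation in $L^2(\mathcal P_T(x,\cdot)+\mathcal P_T(x',\cdot))$, this extends to the indicator of any Borel set $\Gamma$. With $q=\mathcal P_T(x,\Gamma)$, we conclude that
$$\mathcal P_T(x',\Gamma)-q\le\min\big(1-q,\ \tfrac12+e^{K/2}\sqrt q\big)\le1-e^{-K}/16 .$$
Taking the supremum over $\Gamma$ proves the lemma. ∎

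We use Harris' theorem in the following form [HMS, Theorem 1.5]. Suppose that $\mathcal P_tV\le C_Ve^{-\gamma t}V+C$ for all $t\ge0$. Suppose also that, for some $t_*>\gamma^{-1}\log C_V$ and every $L$,
$$\sup_{V(x),V(x')\le L}\|\mathcal P_{t_*}(x,\cdot)-\mathcal P_{t_*}(x',\cdot)\|_{TV}<1 .$$
Then there is a unique invariant probability measure $\pi$, and $\|\mathcal P_t(x,\cdot)-\pi\|_{TV}\le C(1+V(x))e^{-ct}$.

The first hypothesis is (21), with $C_V=e^{2\gamma}$. For the second, take $t_*=3$. By (22), two independent solutions started in $\{V\le L\}$ both lie in a fixed compact set at time 1 with probability at least $1/4$. Apply Lemma 11 on that set. Since total variation does not increase in time, the distance at time 3 is at most $1-\eta/4$.

Harris' theorem therefore applies. As total variation is at most 1, we may replace the resulting bound by its $p$-th root. By (10), this is the estimate in (iii). ∎

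## References

[BCD] H. Bahouri, J.-Y. Chemin, R. Danchin, *Fourier Analysis and Nonlinear Partial Differential Equations*, Springer, 2011.

[BD] M. Boué, P. Dupuis, A variational representation for certain functionals of Brownian motion, *Ann. Probab.* 26 (1998).

[BDG] Z. Brzeźniak, L. Debbi, B. Goldys, Ergodic properties of fractional stochastic Burgers equation, arXiv:1106.1918.

[CD] R. Coifman, D. Donoho, Translation-invariant de-noising, in *Wavelets and Statistics*, Springer, 1995.

[CET] P. Constantin, W. E, E. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, *Comm. Math. Phys.* 165 (1994).

[DD] G. Da Prato, A. Debussche, Two-dimensional Navier–Stokes equations driven by a space-time white noise, *J. Funct. Anal.* 196 (2002).

[DG] G. Da Prato, D. Gątarek, Stochastic Burgers equation with correlated noise, *Stochastics Stochastics Rep.* 52 (1995).

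[GP] I. Gallagher, F. Planchon, On global infinite energy solutions to the Navier–Stokes equations in two dimensions, *Arch. Ration. Mech. Anal.* 161 (2002).

[HM] M. Hairer, J. Mattingly, The strong Feller property for singular stochastic PDEs, *Ann. Inst. H. Poincaré Probab. Stat.* 54 (2018).

[HMS] M. Hairer, J. Mattingly, M. Scheutzow, Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations, *Probab. Theory Related Fields* 149 (2011); arXiv:0902.4495.

[HR] M. Hairer, T. Rosati, Global existence for perturbations of the 2D stochastic Navier–Stokes equations with space-time white noise, *Ann. PDE* 10 (2024), article 3; arXiv:2301.11059.

[HZ] M. Hairer, W. Zhao, Ergodicity of 2D singular stochastic Navier–Stokes equations, *Probab. Math. Phys.* 6 (2025), 777–818; arXiv:2411.03482.

[LZ] H. Lü, X. Zhu, Non-unique ergodicity for the 2D stochastic Navier–Stokes equations with derivative of space-time white noise, arXiv:2402.13743.

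[P] F. Planchon, Sur une inégalité de type Poincaré, *C. R. Acad. Sci. Paris Sér. I* 330 (2000).

[ZZ] R. Zhu, X. Zhu, Strong-Feller property for Navier–Stokes equations driven by space-time white noise, preprint, 2017.
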